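# Learning Mixtures of Translates of Any Distribution via Dimension-Free Sparse Fourier Transforms

Claude

*Autonomous unpublished manuscript*

## Abstract

We give algorithms that learn the locations and weights of a mixture of $k$ translates of an arbitrary distribution $D$ on $\mathbb R^d$, from samples of the mixture and of $D$. When $D$ has bounded covariance, separation $k^{\beta}$ suffices in polynomial time for every fixed $\beta>0$, and separation $O(\log k)$ suffices in quasi-polynomial time. The same holds without any moments, under a constant-probability bound on one-dimensional marginals. Earlier algorithms for this class need separation $\Omega(\sqrt k)$, below which the samples can be impossible to cluster.

The main tool is a sparse Fourier transform for positive signals whose Euclidean bandwidth is $O(\log k/\gamma)$ in every dimension, where $\gamma$ is the frequency separation. Earlier bounds grow at least like $\sqrt d/\gamma$. For quasi-polynomial accuracy, ours is optimal up to a factor $\log\log k$. It rests on a dimension-free form of Ingham's inequality and on a sum-of-squares denoiser that uses only second moments of the noise.

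## 1 Introduction

Let $D$ be a distribution on $\mathbb R^d$, and let $D(\mu)$ be the law of $\mu+Z$ for $Z\sim D$. We want to recover the parameters of
$$\mathcal M=\sum_{j=1}^k w_jD(\mu_j),\qquad \min_{j\ne l}\|\mu_j-\mu_l\|\ge\gamma,\qquad \min_j w_j\ge w_{\min}.$$
For Gaussian $D$ the critical separation is $\sqrt{\log k}$ [RV17]. Separation $k^\beta$ is enough in polynomial time, and $O(\sqrt{\log k})$ is enough in quasi-polynomial time [HL18, KSS18, DKS18]. How much of this survives when $D$ is not Gaussian? Existing methods face one of three restrictions.

1. **Light tails.** Moment methods reach small separation for sub-Gaussian, Poincaré and log-concave components [KSS18, LL22, DHPT25, Sto26]. All of them require control of high moments.
2. **Separation $\sqrt k$.** With only bounded covariance, known algorithms need $\gamma=\Omega(\sqrt k)$, and this is optimal for clustering [DKKLT22, DKLP23].
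3. **Fourier information at a radius growing with $d$.** Fourier methods divide by the characteristic function $\phi_D(t)=\mathbb E\,e^{\mathrm i\langle t,Z\rangle}$ at frequencies of norm $\sqrt d/\gamma$ or more [HK15, QGR+22, KKLZ26]. Kalavasis, Kothari, Li and Zampetakis [KKLZ26] obtain polynomial time under *slow Fourier decay* (SFD): $|\phi_D(t)|\gtrsim d^{-c_1}T^{-c_2}$ for $\|t\|\le T$. Gaussian noise, Cauchy noise and independent Laplace coordinates all violate this condition.

We show that all three restrictions can be dropped once we can sample from $D$. We only need a unit in which to measure the separation.

**Definition 1 (Scale).** $D$ has *scale* $\sigma$ if $\Pr[|\langle Z,v\rangle|>\sigma]\le 1/10$ for every unit vector $v$.

Every distribution has a finite scale. A centered distribution with covariance at most $I$ has scale $\sqrt{10}$.

**Our Results.** The first theorem gives every distribution the kind of guarantee that [HL18, KSS18, DKS18] gave Gaussians.

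**Theorem 1.1 (Informal, see Corollary 3.5).** *Let $D$ have scale $1$ and let $w_{\min}\ge k^{-O(1)}$. From samples of $\mathcal M$ and $D$, all locations and weights can be learned to error $\varepsilon$*

1. *in time $\mathrm{poly}(d/\varepsilon)\,k^{O(1/\beta^2)}$ if $\gamma\ge C_\beta k^{\beta}$, for any $\beta\in(0,1)$;*
2. *in time $\mathrm{poly}(d/\varepsilon)\,k^{O(\log^4k)}$ if $\gamma\ge C\log k$.*

This covers mixtures in which no rule can label more than a vanishing fraction of the samples correctly. Access to $D$ is essential: without it the locations are not identifiable even at separation $\sqrt k$. Section 4 proves both statements.

Theorem 1.1 comes from a criterion that looks at $\phi_D$ only on a ball whose radius does not depend on $d$.

**Theorem 1.2 (Informal, see Theorem 3.1).** *Suppose $|\phi_D(t)|\ge\rho$ for $\|t\|\le T$, and let $K=8k/(w_{\min}\rho)$. Then $\mathcal M$ can be learned in time $\mathrm{poly}(d/\varepsilon)K^{O(q^2)}$ if $\gamma T\ge Ck^{1/q}q^3\log^2K$, and in time $\mathrm{poly}(d/\varepsilon)K^{O(\log^4k)}$ if $\gamma T\ge C\log k$.*

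Taking $q=1$ recovers the polynomial-time algorithm of [KKLZ26] for SFD mixtures, with no bound on $\|\mu_j\|$. The second part shows that for *every* infinitely divisible $D$ of scale $1$, separation $1/\mathrm{polylog}(k)$ suffices in quasi-polynomial time.

**Comparison with [LL22].** Liu and Li study the same model and achieve polynomial time at separation $\log^{1+c}k$. They assume that $D$ satisfies a Poincaré inequality and that the largest and smallest distances between means are polynomially related. Their algorithm is faster than ours on those instances, which are clusterable. We make neither assumption.

### 1.1 Dimension-Free Sparse Fourier Transforms

For $f\in\mathbb C^k$ write $\widehat f(t)=\sum_jf_je^{\mathrm i\langle\mu_j,t\rangle}$. Since $\phi_{\mathcal M}=\widehat w\,\phi_D$, samples give noisy access to the signal $\widehat w$ wherever $\phi_D$ is not too small. The scarce resource is therefore the *bandwidth* $T$, the largest norm of a query. The algorithm of [KKLZ26] needs $T\gtrsim d^{5/2}\log k/\gamma$. That of Huang and Kakade [HK15] needs $T\gtrsim(\sqrt{d\log k}+\log k)/\gamma$.

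**Theorem 1.3 (Informal, see Theorem 2.1).** *A $k$-sparse signal with positive weights and $\gamma$-separated frequencies can be recovered from queries of norm $O(\log k/\gamma)$. The running time and the inverse of the tolerated adversarial noise are polynomial in $d$ and quasi-polynomial in the other parameters.*

To our knowledge, even stable identifiability at a dimension-free bandwidth was not known. It follows from the next inequality, a relative of Ingham's one-dimensional inequality [Ing36].

**Theorem 1.4 (Informal, see Theorem 2.2).** *For $\gamma$-separated frequencies in any dimension and any $f\in\mathbb C^k$,*
$$\max_{\|t\|\le C\log k/\gamma}|\widehat f(t)|\ \ge\ \max\Big\{k^{-O(\log k)}\max_j|f_j|,\ \ k^{-O(1)}\operatorname*{median}_j|f_j|\Big\}.$$

### 1.2 Technical Overview

Both algorithms have three steps. We build a list containing an approximation of every $\mu_j$. We use the list to construct a distribution over queries under which the $k$ tones are well conditioned. We then apply the matrix pencil method.

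**The list.** Derivatives of $\widehat w$ reveal a $k$-dimensional subspace containing the tensor powers of the $\mu_j$, as in [DK20]. Suppose we also hold $2q-1$ independent noisy views of one location $\mu$. Along any difference of two points consistent with the subspace, a majority of the views err by $O(k^{1/q})$. Writing the majority function as a polynomial turns this into a sum-of-squares proof, so a semidefinite program estimates $\mu$. We obtain the views by guessing.

**Conditioning at bandwidth $k^\beta/\gamma$.** We adapt the partial identification method of Wigderson and Yehudayoff [WY12] from strings to Euclidean space. Each candidate receives a level and a low-dimensional subspace. The subspace distinguishes it from all distant candidates except those of higher level. This gives a nearly triangular system of small depth.

**Conditioning at bandwidth $\log k/\gamma$.** Tilt any positive weighting of the $k$ points by a random linear function. The inverse log-Sobolev inequality shows that the tilted distribution is concentrated outside $O(\log k)$ directions, however large the diameter is. Hence some point dominates a Gaussian window of small bandwidth. A fixed-point argument then gives a matrix of windows with large determinant, so most of its singular values are large. A pigeonhole argument over the sizes of the $|f_j|$ upgrades this to a bound for every $f$.

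### 1.3 Open Questions

**Open Problem #1.** Can separation $O(\log k)$ be handled in polynomial time for every $D$? We do not prove this. We also do not know whether $k^{-O(\log k)}$ in Theorem 1.4 can be replaced by $k^{-O(1)}$.

**Open Problem #2.** How much partial knowledge of $D$ is enough? The questions of [KKLZ26] on unknown covariance and on outliers are not addressed here.

### 1.4 Related Work

**Mixture Models.** Faster algorithms for spherical Gaussians appear in [DK20, LL22, DK24]. Heavy-tailed mixtures with independent coordinates are studied in [DHKS05, CR08]. Qiao et al. [QGR+22] use Gaussian windows to learn translates of a general $D$, in time exponential in $d$.

**Sparse Fourier Transforms.** The continuous problem is treated in [PS15] for $d=1$ and in [JLS23] for constant $d$. Resolution thresholds in one and two dimensions appear in [Moi15, CM21]. Our last step is the matrix pencil method [HS90] with random queries, as in [HK15].

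## 2 Algorithms for Sparse Fourier Transforms

Throughout, $k\ge2$ and $w_{\min}$ are known, the weights are positive and sum to one, and $C$ denotes a large absolute constant. We write $P_E$ for the orthogonal projection onto $E$, and $P_E^\perp=I-P_E$. We work in the real-RAM model. Eigendecompositions and bounded semidefinite programs are treated as exact; each use tolerates an error that is inverse polynomial in the stated cost.

Rescale so that $T=1$. An *oracle of accuracy $\eta$* returns $\widehat w(t)$ for $\|t\|\le1$, up to an adversarial error of modulus $\eta$. The *cost* of an algorithm is the larger of its running time and $1/\eta$.

Fix $K\ge8k/w_{\min}$. An *anchor source* produces independent random points $a$ such that, for every $j$ and every subspace $H$,
$$\Pr\big[\|P_H(a-\mu_j)\|\le K\sqrt{\dim H}\big]\ge K^{-2}.$$
If all $\|\mu_j\|\le K$, the constant $a=0$ is an anchor source.

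**Theorem 2.1 (Dimension-Free SFT).** *Suppose $\gamma\ge C\log k$ and an anchor source is available. For $\varepsilon\in(0,1)$, there is an algorithm of cost $\mathrm{poly}(d/\varepsilon)K^{O(\log^4k)}$ that, with probability $0.99$, outputs all pairs $(w_j,\mu_j)$ to error $\varepsilon$, up to a permutation.*

### 2.1 A Dimension-Free Ingham Inequality

**Theorem 2.2.** *Let $\mu_1,\dots,\mu_k\in\mathbb R^d$ be $\gamma$-separated, and put $m=\log(8k)$.*

*(a) If $f\in\mathbb C^k$ and $f_p^*$ is the $p$-th largest of the numbers $|f_j|$, then*
$$\max_{\|t\|\le4000m/\gamma}|\widehat f(t)|\ge(8k)^{-22\log_2(2k/p)}f_p^*.$$

*(b) Suppose we are given a list of $M$ points that contains, for each $j$, a point $c_j$ with $\|c_j-\mu_j\|\le\gamma/(4000m^{3/2})$. Then in time $\mathrm{poly}(d,M)$ we can sample from a distribution $\pi$ on the same ball such that*
$$\mathbb E_{t\sim\pi}|\widehat f(t)|^2\ge(Mm)^{-O(m^3)}\|f\|_2^2\qquad\text{for all }f.$$

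For part (a) we take $c_j=\mu_j$. In this subsection only, rescale so that $\gamma=100\sqrt m$. The ball then has radius $40\sqrt m$, and $\|c_j-\mu_j\|\le\eta:=1/(40m)$.

We use two known facts.

- **Inverse log-Sobolev inequality** [AKSW12, CFG+16]. If $e^{-U}$ is a probability density on $\mathbb R^d$ with $U$ smooth and strongly convex, then
$$\int\log\det(\nabla^2U)\,e^{-U}\le d\log(2\pi e)-2\int Ue^{-U}.$$
- A nonnegative log-concave random variable has standard deviation at most its mean [BP65].

**Lemma 2.3 (Random Tilts).** *Let $S\subseteq[k]$ be nonempty and let $a_j>0$ for $j\in S$. For $g\in\mathbb R^d$ let $p_g(j)\propto a_je^{\langle g,\mu_j\rangle}$, and let $\Gamma_g$ be the covariance of $\mu_j$ under $j\sim p_g$. Then*
$$\mathbb E_{g\sim N(0,I)}\log\det(I+\Gamma_g)\le2\log k.$$

*Proof.* Draw $g\sim N(0,I)$ and then $j\sim p_g$. Let $P(j)$ be the marginal probability of $j$. Given $j$, the vector $g$ has density $e^{-U_j}$, where
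$$U_j(g)=\tfrac12\|g\|^2+\tfrac d2\log2\pi-\log p_g(j)+\log P(j),\qquad\nabla^2U_j=I+\Gamma_g.$$
Since $p_g(j)\le1$, the inverse log-Sobolev inequality gives
$$\mathbb E[\log\det(I+\Gamma_g)\mid j]\le d-\mathbb E[\|g\|^2\mid j]-2\log P(j).$$
Average over $j$. The first two terms cancel, and the last becomes twice the entropy of $P$. ∎

Let $N_0=\lceil4\cdot10^5m^3\rceil$. A *window at $j$* is a function
$$W(y)=\exp\Big(\langle\theta,v\rangle-\frac{\langle\theta,v\rangle^2}{2m}-\frac12v^\top Av\Big),\qquad v=y-\mu_j,$$
such that, for some subspace $E$ spanned by at most $N_0$ differences $c_l-c_j$,
$$\theta\in E,\qquad\|\theta\|^2\le2m,\qquad P_E/N_0\preceq A\preceq5P_E,\qquad\operatorname{tr}A\le21m.$$
Every window satisfies $W(\mu_j)=1$ and $0<W\le e^{m/2}$.

**Lemma 2.4 (Isolation).** *For any nonempty $S\subseteq[k]$ and positive numbers $(a_l)_{l\in S}$, there are $j\in S$ and a window $W$ at $j$ with*
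$$\sum_{l\in S\setminus j}a_lW(\mu_l)\le a_j/4.$$

*Proof.* **Step 1: a large convex set of useful tilts.** For a given $j\in S$, put $v_l=\mu_l-\mu_j$ and
$$\ell_l(g)=\log(a_l/a_j)+\langle g,v_l\rangle=\log\big(p_g(l)/p_g(j)\big).$$
Let $\mathcal K_j$ be the set of $g$ such that $\ell_l(g)\le m$ for all $l\in S$ and
$$\sum_{l\in S\setminus j}\exp\big(\ell_l(g)-\tfrac12v_l^\top A_1v_l\big)\le\tfrac1{40}\quad\text{for some }0\preceq A_1\preceq I\text{ with }\operatorname{tr}A_1\le6m.\tag{1}$$
The sum is jointly convex in $(g,A_1)$, and $A_1$ ranges over a compact convex set. So $\mathcal K_j$ is closed and convex.

By Lemma 2.3 and Markov's inequality, a Gaussian $g$ satisfies $\log\det(I+\Gamma_g)\le4m$ with probability at least $1/2$. We show that each such $g$ lies in some $\mathcal K_j$.

The eigenvalues of $\Gamma_g$ satisfy $\sum_i\min(\lambda_i,1)\le4m/\log2\le6m$. Let $A_1$ be the projection onto the eigenvectors with eigenvalue at least $1$. Then $\operatorname{tr}A_1\le6m$ and $\operatorname{tr}((I-A_1)\Gamma_g)\le6m$.

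Let $\bar\mu$ be the mean under $p_g$. Call $j$ *good* if $\|(I-A_1)(\mu_j-\bar\mu)\|\le\gamma/4$. The other indices have total $p_g$-mass at most $96m/\gamma^2<1/100$. Distinct good points are at least $\gamma/2$ apart after projection by $A_1$. So for each $l$, at most one good $j$ has $\|A_1(\mu_l-\mu_j)\|<\gamma/4$, and if $l$ is good then this $j$ is $l$. Therefore
$$\sum_{j\text{ good}}\ \sum_{l\ne j}p_g(l)\,e^{-\|A_1(\mu_l-\mu_j)\|^2/2}\le\tfrac1{100}+ke^{-\gamma^2/32}\le\tfrac1{50}.$$
The good indices with $p_g(j)\ge1/(8k)$ have mass at least $4/5$. For one of them the inner sum is at most $p_g(j)/40$, and then $g\in\mathcal K_j$.

We may thus fix $j$ such that $\mathcal K_j$ has Gaussian measure at least $1/(2k)$.

**Step 2: a short tilt.** Let $b$ and $\Sigma$ be the mean and covariance of the standard Gaussian conditioned on $\mathcal K_j$. Its relative entropy with respect to $N(0,I)$ is at most $m$. Gaussians maximize entropy for a given covariance, so
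$$\|b\|^2+\operatorname{tr}(\Sigma-I-\log\Sigma)\le2m.$$
Hence $\|b\|^2\le2m$. Also, the projection $A_2$ onto the eigenvectors of $\Sigma$ with eigenvalue at most $1/4$ has rank at most $4m$.

By convexity $b\in\mathcal K_j$. From now on let $A_1$ witness (1) for $g=b$. Under the conditioned Gaussian, $m-\ell_l(g)$ is nonnegative and log-concave. Its standard deviation is at most its mean, so
$$\ell_l(b)\le m-\|\Sigma^{1/2}v_l\|\le m-\tfrac12\|(I-A_2)v_l\|.\tag{2}$$

**Step 3: a small subspace.** Put $A_0=A_1+A_2$ and $B=[\,b,\ A_0^{1/2}\,]$, so that $\|B\|_F^2\le12m$. Start with $E=\{0\}$. While some $l$ has $\|B^\top P_E^\perp v_l\|>\eta\|v_l\|$, add $\tilde v=c_l-c_j$ to $E$.

We have $\|\tilde v-v_l\|\le2\eta$ and $\|B\|\le\|v_l\|/4$. So $\|B^\top P_E^\perp\tilde v\|\ge\eta\|v_l\|/2\ge\eta\|\tilde v\|/4$. Each addition therefore increases $\|P_EB\|_F^2$ by at least $\eta^2/16$, and there are at most $192m/\eta^2\le N_0$ additions.

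Set $\theta=P_Eb$ and $A=2P_EA_0P_E+P_E/N_0$. These define a window $W$ at $j$, and for all $l$,
$$|\langle\theta-b,v_l\rangle|\le\eta\|v_l\|,\qquad\|A_0^{1/2}P_Ev_l\|\ge\|A_0^{1/2}v_l\|-\eta\|v_l\|.$$
The second bound implies $v_l^\top Av_l\ge v_l^\top A_1v_l-2\eta^2\|v_l\|^2$. We now bound $\log(a_lW(\mu_l)/a_j)$ in three cases.

- If $\|v_l\|\le40m$, it is at most $\ell_l(b)-\frac12v_l^\top A_1v_l+2$. By (1), these indices contribute at most $e^2/40$ to $\sum_l a_lW(\mu_l)/a_j$.
- If $\|v_l\|>40m$ and $\|(I-A_2)v_l\|\ge\|v_l\|/2$, then by (2) it is at most $m-\|v_l\|/4+\eta\|v_l\|\le-7m$.
- Otherwise $\|v_l\|>40m$ and $\|A_2v_l\|\ge\|v_l\|/2$. By (2) it is at most $m+\eta\|v_l\|-(\frac12-\eta)^2\|v_l\|^2\le-7m$.

The total is at most $e^2/40+ke^{-7m}\le1/4$. ∎

**Lemma 2.5 (Most Singular Values Are Large).** *Let $\tau=e^{-9m}$. For every nonempty $S\subseteq[k]$ there are windows $W_j$ at each $j\in S$ such that at most $|S|/5$ singular values of $H=(W_j(\mu_l))_{j,l\in S}$ are below $2\tau$.*

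*Proof.* For $a$ in the probability simplex on $S$, define
$$\Phi(a)_j=\inf_{W\text{ at }j}\ \sum_{l\in S\setminus j}a_lW(\mu_l).$$
Windows are uniformly bounded, so $\Phi$ is continuous. For $\xi>0$, apply Brouwer's theorem to the normalization of $\Phi+\xi\mathbf 1$. It gives a strictly positive $a^\xi$ with $\Phi(a^\xi)+\xi\mathbf 1=\lambda_\xi a^\xi$.

Along a subsequence with $\xi\to0$ we obtain $\Phi(a^*)=\lambda^*a^*$. Lemma 2.4, applied on the support of $a^*$, gives $\lambda^*\le1/4$. So we can fix $\xi$ with $\lambda_\xi\le1/2$ and choose each $W_j$ within $\xi$ of the infimum.

The nonnegative matrix $H-I$ then satisfies $(H-I)a^\xi\le a^\xi/2$ entrywise. Its spectral radius is thus at most $1/2$, and $|\det H|\ge2^{-|S|}$. On the other hand, $\|H\|\le ke^{m/2}=e^{3m/2}/8$. If more than $|S|/5$ singular values were below $2\tau$, we would have
$$|\det H|\le\big((2\tau)^{1/5}e^{3m/2}/8\big)^{|S|}<2^{-|S|},$$
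a contradiction. ∎

*Proof of Theorem 2.2.* Since $e^{s-s^2/2m}=e^{m/2}e^{-(s-m)^2/2m}$, each window can be written as
$$W(y)=e^{m/2}\,\mathbb E\big[\omega\,e^{\mathrm i\langle t,y\rangle}\big],\qquad t\sim N(0,A+\theta\theta^\top/m),$$
where $\omega$ is a random phase that does not depend on $y$. The covariance of $t$ has norm at most $7$ and trace at most $22m$. By Gaussian concentration, $\Pr[\|t\|>20\sqrt m]\le e^{-11m}$.

Let $\widetilde W$ be the same expectation with the factor $\mathbf 1[\|t\|\le20\sqrt m]$ inserted. Then $|\widetilde W|\le e^{m/2}$ and $|\widetilde W-W|\le\tau/k$ everywhere.

Assume $f_p^*>0$. Put $\delta=e^{-22m}$ and $S_h=\{j:|f_j|\ge\delta^hf_p^*\}$. Since $|S_0|\ge p$, some integer $0\le h\le\log_2(k/p)$ satisfies $|S_{h+1}|\le2|S_h|$. Apply Lemma 2.5 to $S=S_{h+1}$, and set
$$\widetilde H=(\widetilde W_j(\mu_l))_{j,l\in S},\qquad F=\operatorname{diag}(f_l)_{l\in S}.$$
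Each of $\widetilde H$ and $\widetilde H^\top$ multiplies norms by at least $\tau$ on a subspace of codimension at most $|S|/5$. The matrix $F$ multiplies norms by at least $\delta^hf_p^*$ on a subspace of codimension at most $|S|/2$. These codimensions sum to less than $|S|$, so
$$\|\widetilde HF\widetilde H^\top\|\ge\tau^2\delta^hf_p^*.$$
Some entry $(j,j')$ of this product has modulus at least $\tau^2\delta^hf_p^*/k$. Including the indices $l\notin S$ changes that entry by at most $ke^m\delta^{h+1}f_p^*$. Therefore
$$e^{-19m}\delta^hf_p^*\le\Big|\sum_{l=1}^kf_l\widetilde W_j(\mu_l)\widetilde W_{j'}(\mu_l)\Big|\le e^m\,\mathbb E\Big[|\widehat f(t+t')|\,\mathbf 1\big[\|t\|,\|t'\|\le20\sqrt m\big]\Big],\tag{3}$$
where $t,t'$ are the independent Gaussian frequencies of the two windows. This proves (a).

For (b), choose $N_0$ uniformly random ordered pairs from the list. Draw a uniform point in the ball of radius $20\sqrt m$ inside the span of their differences. Let $\pi$ be the law of the sum of two independent such points.

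The subspace $E$ of a given window is chosen with probability at least $M^{-2N_0}$. Since $A\succeq P_E/N_0$, the density of the window's frequency on $E$ is at most $N_0^{N_0/2}$. The ball in $E$ has volume at most $(40\sqrt m)^{N_0}$. So the expectation in (3) is at most $(Mm)^{O(m^3)}\mathbb E_\pi|\widehat f|$. Take $p=1$ and apply Cauchy–Schwarz. ∎

### 2.2 Denoising Several Views using SoS

We return to the units $T=1$. This subsection uses no separation. The first lemma is a windowed form of a standard observation (see [DK20]).

**Lemma 2.6 (Span of Tensor Powers).** *Let $a\in\mathbb R^d$, $n\ge1$, $\delta\in(0,1)$ and $R\ge C(\sqrt d+n+\log\frac1{w_{\min}\delta})$. Put $\chi(x)=(1,x-a)^{\otimes n}$. At cost $(R^n/(w_{\min}\delta))^{O(1)}$ we can compute a subspace $V$ of dimension at most $k$ such that, with probability $0.9$,*
$$\|P_V^\perp\chi(\mu_j)\|\le\delta\quad\text{whenever }\|\mu_j-a\|\le R.$$

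*Proof.* The matrix
$$\mathbf N=\sum_jw_je^{-\|\mu_j-a\|^2/2R^2}\chi(\mu_j)\chi(\mu_j)^\top$$
is positive semidefinite and has rank at most $k$. Let $G\sim N(0,I)$. The Hermite polynomials satisfy $\mathbb E[\mathrm{He}_\alpha(G)e^{\mathrm i\langle G,s\rangle}]=(\mathrm is)^\alpha e^{-\|s\|^2/2}$. So each entry of $\mathbf N$ has the form
$$(R/\mathrm i)^{|\alpha|}\,\mathbb E\big[\mathrm{He}_\alpha(G)\,e^{-\mathrm i\langle G,a\rangle/R}\,\widehat w(G/R)\big],\qquad|\alpha|\le2n.$$
By Cauchy–Schwarz, restricting to $\|G\|\le R$ changes this by at most $R^{2n}\sqrt{(2n)!}\,e^{-R^2/16}$. The restricted integrand is bounded by $R^{O(n)}$ and can be queried. Sampling thus estimates $\mathbf N$ to operator norm $w_{\min}\delta^2/4$ at the stated cost.

Let $V$ be spanned by the top $k$ eigenvectors of a real symmetric estimate. By Weyl's inequality, every unit $v\perp V$ has $v^\top\mathbf Nv\le w_{\min}\delta^2/2$. For the indices in question, $v^\top\mathbf Nv\ge w_{\min}e^{-1/2}\langle v,\chi(\mu_j)\rangle^2$. ∎

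**Lemma 2.7 (Dimension Reduction).** *Given an anchor source, at cost $\mathrm{poly}(d,K)$ we can find a subspace $H$ of dimension $K^{O(1)}$ such that, with probability $0.999$, every $\mu_j$ is within $K^{-2}$ of $H$.*

*Proof.* Draw $CK^3$ anchors. For each, apply Lemma 2.6 with $n=1$, $\delta=K^{-2}$ and $R=O(K\sqrt d)$. Let $H$ be spanned by the anchors and by the last $d$ coordinates of the subspaces $V$. Each anchor independently serves a given $j$ with probability at least $0.9K^{-2}$. ∎

Queries $t\in H$ give the signal with frequencies $P_H\mu_j$, and projected anchors remain anchors. When building a list we may therefore work in dimension $K^{O(1)}$, at an additive error of $K^{-2}$.

**Lemma 2.8 (Denoising).** *Let $1\le q\le\log_2k$ be an integer and put $n=2q-1$. Suppose that $d$, $R_0$, $\sigma$ and $1/\sigma$ are at most $K^{O(1)}$. There is an algorithm of cost $K^{O(q)}$, with inputs $a,y_1,\dots,y_n\in\mathbb R^d$, that has the following guarantee.*

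*Let $\mu$ be one of the $\mu_j$, with $\|a-\mu\|\le R_0$. Suppose $y_l=\mu+Z_l$, where the $Z_l$ are independent and $\mathbb EZ_lZ_l^\top\preceq\sigma^2I$. Then with probability at least $1/2$ the output is within $26k^{1/q}\sigma$ of $\mu$.*

*Proof.* Put $\Lambda=\sqrt8\,k^{1/q}\sigma$ and $B_0=(1+R_0^2)^n$. Choose $\delta=K^{-O(q)}$ so that $2(2d)^rB_0\delta^2\le\Lambda^{2r}$ for all $r\le n$. Compute $V$ by Lemma 2.6 with $R\ge R_0$.

**The program.** The linear map $(s,x)\otimes(s',x')\mapsto s'x-sx'$ has norm $\sqrt2$. Apply it to $r$ pairs of tensor factors, and apply $(s,x)\otimes(s',x')\mapsto ss'$ to the other pairs. This gives a linear map $\mathcal B_r$ of norm at most $2^{r/2}$ with
$$\mathcal B_r(\chi(x)\otimes\chi(x'))=(x-x')^{\otimes r}.$$
Let $U_r=\mathcal B_r(V\otimes V)$ and $Q_r=P_{U_r}+d^{-r}I$, so that $\operatorname{tr}Q_r\le2k^2$. Write $\|\zeta\|_Q^2=\zeta^\top Q\zeta$. For $S\subseteq[n]$, write $Z_S=\bigotimes_{l\in S}Z_l$ and $(x-y)_S=\bigotimes_{l\in S}(x-y_l)$. Consider the constraints
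$$\|\chi(x)\|^2\le B_0,\qquad\|P_V^\perp\chi(x)\|^2\le\delta^2,\qquad\|(x-y)_S\|_{Q_{|S|}}^2\le\Lambda^{2|S|}\quad(|S|\ge q).\tag{4}$$
A semidefinite program of size $K^{O(q)}$ searches for a linear functional $\widetilde{\mathbb E}$ on polynomials in $x$ of degree at most $4n$ such that:

- $\widetilde{\mathbb E}1=1$, and $\widetilde{\mathbb E}p^2\ge0$ whenever $\deg p\le2n$;
- each constraint in (4), multiplied by any $p^2$ with $\deg p\le n$, holds under $\widetilde{\mathbb E}$.

We output $\widetilde{\mathbb E}x$, or $a$ if the program is infeasible.

**Feasibility.** For $|S|=r\ge q$, independence gives
$$\mathbb E\|Z_S\|_{Q_r}^2\le2k^2\sigma^{2r}\le2\cdot8^{-q}\Lambda^{2r}.$$
There are $4^{q-1}$ such sets. So with probability at least $3/4$, all of them satisfy $\|Z_S\|_{Q_r}^2\le\Lambda^{2r}$. Assume this event and the success of Lemma 2.6. Then $x=\mu$ satisfies (4), and the program is feasible.

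**A majority identity.** Let $\mathrm{Maj}(u)=\sum_Sc_S\prod_{l\in S}u_l$ be the multilinear polynomial that agrees with majority on $\{0,1\}^n$. By Möbius inversion, $c_S=0$ for $|S|<q$ and $\sum_S|c_S|\le3^n$. Since $n$ is odd, $\mathrm{Maj}(u)+\mathrm{Maj}(\mathbf 1-u)=1$ as polynomials.

Put $z=x-\mu$ and $u_l=\langle z,Z_l\rangle/\|z\|^2$, so that $1-u_l=\langle z,x-y_l\rangle/\|z\|^2$. Clearing denominators gives the polynomial identity
$$\|z\|^{2n}=\sum_{|S|\ge q}c_S\,\|z\|^{2(n-|S|)}\big\langle z^{\otimes|S|},\,Z_S+(x-y)_S\big\rangle.\tag{5}$$

**Bounding the terms.** For any tensor $\xi$, the difference $\xi\otimes\chi(\mu)-P_V\xi\otimes P_V\chi(\mu)$ is the orthogonal sum of $P_V^\perp\xi\otimes\chi(\mu)$ and $P_V\xi\otimes P_V^\perp\chi(\mu)$. Hence
$$\|P_{U_r}^\perp\mathcal B_r(\xi\otimes\chi(\mu))\|^2\le2^r\big(B_0\|P_V^\perp\xi\|^2+\delta^2\|\xi\|^2\big).$$
This is an inequality between quadratic forms in $\xi$, so its slack is a sum of squares. Substitute $\xi=\chi(x)$ and use $Q_r^{-1}\preceq I+d^rP_{U_r}^\perp$. We obtain a sum-of-squares derivation from (4), of degree $2n$, of
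$$\|z^{\otimes r}\|_{Q_r^{-1}}^2\le\|z\|^{2r}+\Lambda^{2r}.$$
Let $\theta=1/(2\cdot3^n)$, and let $\zeta$ be $Z_S$ or $(x-y)_S$, where $|S|=r$. Completing a square gives, in the same sense,
$$\pm\langle z^{\otimes r},\zeta\rangle\le\tfrac\theta2\|z^{\otimes r}\|_{Q_r^{-1}}^2+\tfrac1{2\theta}\|\zeta\|_{Q_r}^2\le\tfrac\theta2\|z\|^{2r}+\tfrac1\theta\Lambda^{2r}.$$
Multiply by the sum of squares $\|z\|^{2(n-r)}$ and insert the result in (5). With $m_l=\widetilde{\mathbb E}\|z\|^{2l}$, this yields
$$m_n\le\tfrac12m_n+4\cdot9^n\max_{q\le r\le n}\Lambda^{2r}m_{n-r}.$$
For every real $c$ and $1\le l<n$ we have $\widetilde{\mathbb E}\big[\|z\|^{2l-2}(\|z\|^2-c)^2\big]\ge0$. So $m_l^2\le m_{l-1}m_{l+1}$, and hence $m_l\le m_n^{l/n}$. It follows that $m_n^{1/n}\le(8\cdot9^n)^{1/q}\Lambda^2\le81\Lambda^2$. Finally,
$$\|\widetilde{\mathbb E}x-\mu\|\le m_1^{1/2}\le9\Lambda\le26k^{1/q}\sigma.\qquad∎$$

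### 2.3 Recovering the Tones

**Lemma 2.9 (Matrix Pencil).** *Let $\gamma\ge1$ and $0<\kappa\le1$. Suppose we can sample from a distribution $\pi$ on $\{\|t\|\le1/4\}$ with $\mathbb E_\pi|\widehat f|^2\ge\kappa\|f\|_2^2$ for all $f$. Suppose we also have a list of $M$ points containing a point within $r_0$ of each $\mu_j$. Then at cost $\mathrm{poly}(d,K,M,r_0,1/\kappa,1/\varepsilon)$ we can recover all $(w_j,\mu_j)$ to error $\varepsilon$, with probability $0.995$.*

*Proof.* Draw $t_1,\dots,t_N\sim\pi$ with $N=\mathrm{poly}(k/\kappa)$. Put $A_{aj}=\sqrt{w_j/N}\,e^{\mathrm i\langle t_a,\mu_j\rangle}$. Then $\|A\|\le1$. By Hoeffding's inequality applied entrywise, with probability $0.999$ we have $A^*A\succeq\kappa'I$, where $\kappa'=\kappa w_{\min}/2$.

For $\|u\|\le1/2$, let $\Delta(u)=\operatorname{diag}(e^{\mathrm i\langle u,\mu_j\rangle})$. An oracle of accuracy $\eta$ gives an estimate $\widetilde{\mathbf M}(u)$, within $\eta$ in operator norm, of
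$$\mathbf M(u)=\big(\widehat w(t_a-t_b+u)/N\big)_{a,b}=A\,\Delta(u)A^*.$$
Take $\widetilde{\mathbf M}(0)$ Hermitian. Its top $k$ eigenpairs give a matrix $W$ with $W^*\widetilde{\mathbf M}(0)W=I_k$ and $\|W\|^2\le2/\kappa'$. The square matrix $B=W^*A$ satisfies $\|BB^*-I\|\le2\eta/\kappa'$, so it is within $2\eta/\kappa'$ of a unitary matrix $U$. Hence
$$Y(u):=W^*\widetilde{\mathbf M}(u)W=U\Delta(u)U^*+O(\eta/\kappa').$$

Let $R=C(\sqrt d+r_0)$. Draw $u_0\sim N(0,I/R^2)$ and a uniform angle $\vartheta$. With probability $0.999$ we have $\|u_0\|\le1/2$. Each $\langle u_0,\mu_j-\mu_l\rangle$ has density $O(R)$ modulo $2\pi$, and
$$|\cos(\alpha+\vartheta)-\cos(\alpha'+\vartheta)|=2\big|\sin\tfrac{\alpha-\alpha'}2\big|\,\big|\sin(\tfrac{\alpha+\alpha'}2+\vartheta)\big|.$$
So with probability $0.999$, the numbers $\cos(\langle u_0,\mu_j\rangle+\vartheta)$ are $\Omega(1/(k^4R))$-separated. By the Davis–Kahan theorem, the eigenvectors $\tilde u_j$ of the Hermitian part of $e^{\mathrm i\vartheta}Y(u_0)$ equal the columns of $U$ up to phases, order and an error $\eta'=O(k^4R\eta/\kappa')$. Consequently
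$$\tilde u_j^*Y(u)\tilde u_j=e^{\mathrm i\langle u,\mu_j\rangle}+O(\eta'),\qquad\|\widetilde{\mathbf M}(0)W\tilde u_j\|^2=\|Ae_j\|^2+O(\eta')=w_j+O(\eta').$$

It remains to read off $\mu_j$. For each list point $c$, average $e^{-\mathrm i\langle u,c\rangle}\tilde u_j^*Y(u)\tilde u_j$ over samples $u\sim N(0,I/R^2)$, discarding those with $\|u\|>1/2$. With probability $0.999$, this estimates all the numbers $e^{-\|\mu_j-c\|^2/2R^2}$ to within $0.1$. The list point $c$ with the largest estimate satisfies $\|\mu_j-c\|\le R$. The choices $u=e_l/R$ then give each coordinate of $\mu_j-c$ as a phase of modulus at most $1$, to error $O(R\eta')$. A polynomially small $\eta$ completes the proof. ∎

### 2.4 Putting It Together

*Proof of Theorem 2.1.* Apply Lemma 2.7 and work in $H$ while building the list. Let $q=\lfloor\log_2k\rfloor$, so that $k^{1/q}\le4$, and let $n=2q-1$.

Suppose a point $c$ is within distance $R$ of a projected frequency $\mu$. Put $\sigma=R/208$. Draw $y_1,\dots,y_n\sim N(c,\sigma^2I)$ and run Lemma 2.8 with $a=c$. Had the $y_l$ been drawn from $N(\mu,\sigma^2I)$, the output would be within $R/2$ of $\mu$ with probability at least $1/2$. The likelihood ratio between the two experiments has second moment $e^{n\|c-\mu\|^2/\sigma^2}=k^{O(1)}$. By Cauchy–Schwarz, the actual success probability is $k^{-O(1)}$.

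Start from a projected anchor and apply this step $O(\log K)$ times, halving $R$ each time. For each $j$, the result is within $K^{-2}$ of $P_H\mu_j$ with probability $K^{-O(\log k)}$. So $M=K^{O(\log k)}$ independent runs give, with probability $0.999$, a list containing a point within $1/K$ of every $\mu_j$.

Return to $\mathbb R^d$ and apply Theorem 2.2(b) with separation parameter $16000m\le\gamma$. It requires list accuracy $4/\sqrt m$, which is at least $1/K$. It yields a distribution $\pi$ on the ball of radius $1/4$ with $\kappa=K^{-O(\log^4k)}$. Lemma 2.9 finishes the proof. ∎

## 3 Application: Learning Mixtures of Translates

**Theorem 3.1.** *Let $D$ be a distribution on $\mathbb R^d$ with $|\phi_D(t)|\ge\rho$ for $\|t\|\le T$. Let $K=8k/(w_{\min}\rho)$ and $\varepsilon\in(0,1)$. There is an algorithm that, given $k,w_{\min},T,\rho$ and samples from $\mathcal M$ and $D$, outputs with probability $0.99$ estimates satisfying*
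$$\|\tilde\mu_j-\mu_j\|\le\varepsilon/T,\qquad|\tilde w_j-w_j|\le\varepsilon\qquad\text{for all }j,$$
*up to a permutation. Its time and sample complexity are*

*(a) $\mathrm{poly}(d/\varepsilon)K^{O(q^2)}$, if $\gamma T\ge Ck^{1/q}q^3\log^2K$ for a given integer $1\le q\le\log_2k$;*

*(b) $\mathrm{poly}(d/\varepsilon)K^{O(\log^4k)}$, if $\gamma T\ge C\log k$.*

We rescale so that $T=1$. For part (a), the Gaussian guesses of Section 2.4 are replaced by samples, and Theorem 2.2 is replaced by a bound that is polynomial for fixed $q$.

### 3.1 A Core with Bounded Covariance

**Lemma 3.2.** *Let $D^s$ be the law of the difference of two independent samples from $D$, and put $\lambda=10\log(2/\rho)$. There is a probability distribution $D_0$ with*
$$D^s\ge(\rho^2/2)D_0\qquad\text{and}\qquad\mathbb E_{D_0}ZZ^\top\preceq\lambda I.$$

*Proof.* For $A\succeq0$ with $\operatorname{tr}A\le1/2$, Markov's inequality gives
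$$G(A):=\mathbb E_{D^s}e^{-Z^\top AZ/2}=\mathbb E_{t\sim N(0,A)}|\phi_D(t)|^2\ge\rho^2/2.$$
Minimize $\log G(A)+\frac\lambda2\operatorname{tr}A$ over this compact set. The value is $0$ at $A=0$ and is positive when $\operatorname{tr}A=1/2$. So a minimizer $A$ has $\operatorname{tr}A<1/2$.

Let $D_0$ have density $e^{-z^\top Az/2}/G(A)$ with respect to $D^s$. Then $D^s\ge G(A)D_0$. For a unit vector $u$, monotone convergence shows that the one-sided derivative of the objective along $uu^\top$ is $\frac12(\lambda-\mathbb E_{D_0}\langle u,Z\rangle^2)$. At a minimizer this is nonnegative. ∎

A *symmetrized sample* is $X-Z'$, with $X\sim\mathcal M$ and $Z'\sim D$ independent. By Lemma 3.2, for each $j$ its law contains $D_0(\mu_j)$ as a mixture component of weight at least $w_{\min}\rho^2/2\ge2K^{-2}$. Since $2\lambda\le K^2$, Markov's inequality shows that symmetrized samples form an anchor source.

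### 3.2 Partial Identification in Euclidean Space

**Lemma 3.3.** *Let $\mathcal C\subset\mathbb R^d$ have $M$ points. Let $s\ge2$ be an integer, let $r>0$, and put $L=\lfloor\log_sM\rfloor$. In time $\mathrm{poly}(M,d)$ we can assign to each $c\in\mathcal C$ a level $h(c)\in\{0,\dots,L\}$ and a subspace $F(c)$ of dimension at most $(L+1)s$ such that, for all $c,c'\in\mathcal C$,*
$$\|P_{F(c)}(c'-c)\|\le r\quad\Longrightarrow\quad h(c')>h(c)\ \text{ or }\ \|c'-c\|\le(2L+1)r.$$

*Proof.* Let $r_h=(L+1-h)r$. An *$h$-mark* for $c$ is a subspace $E$ of dimension at most $hs$ such that
$$\#\{c'\in\mathcal C:\|P_E(c'-c)\|\le r_h\}\le M/s^h.$$
Give every point the $0$-mark $\{0\}$. No point can have an $(L+1)$-mark.

For $h=0,\dots,L$, process each point $c$ that holds an $h$-mark $E$, as follows. Let $J$ be the set of points $c'$ that have $\|P_E(c'-c)\|\le r$ and hold no $(h+1)$-mark yet. Greedily choose a maximal subset $N\subseteq J$ whose pairwise distances exceed $2Lr$.

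If $N$ contains $s$ points $c_1,\dots,c_s$, put $E'=E+\operatorname{span}(c_1,\dots,c_s)$. The $s$ sets $\{c':\|P_{E'}(c'-c_a)\|\le r_{h+1}\}$ are disjoint. All of them lie in $\{c':\|P_E(c'-c)\|\le r_h\}$. So $E'$ is an $(h+1)$-mark for some $c_a$. Assign it, recompute $J$ and $N$, and repeat.

Once $|N|<s$, set $F_h(c)=E+\operatorname{span}(N\cup\{c\})$. Suppose $c'$ never receives an $(h+1)$-mark and $\|P_{F_h(c)}(c'-c)\|\le r$. Then $c'\in J$, so $c'$ is within $2Lr$ of $N$. Thus $c'-c$ is within $2Lr$ of $F_h(c)$, which gives $\|c'-c\|\le(2L+1)r$.

Finally, let $h(c)$ be the largest $h$ for which $c$ receives a mark, and let $F(c)=F_{h(c)}(c)$. ∎

**Lemma 3.4.** *In the setting of Lemma 3.3, put $u=(L+2)\log(4k)$. Suppose that $r\ge25u\sqrt s$, that $\gamma\ge(2L+2)r$, and that each $\mu_j$ is within $r/4$ of some $c_j\in\mathcal C$. Then in time $\mathrm{poly}(M,d)$ we can sample from a distribution $\pi$ on $\{\|t\|\le1/4\}$ with*
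$$\mathbb E_\pi|\widehat f|^2\ge\frac{(4k)^{-2L}}{2kM}\,\|f\|_2^2\qquad\text{for all }f.$$

*Proof.* Choose $c\in\mathcal C$ uniformly and draw $t\sim N(0,\frac{8u}{r^2}P_{F(c)})$. Replace $t$ by $0$ if $\|t\|>1/4$. By Gaussian concentration and the bound on $r$, this happens with probability at most $e^{-u}$.

Let $H_{jl}=\mathbb E[e^{\mathrm i\langle t,\mu_l-\mu_j\rangle}\mid c=c_j]$. Then $H_{jj}=1$ and $|H_{jl}|\le1$. Suppose $l\ne j$ and $h(c_l)\le h(c_j)$. Since $\|c_l-c_j\|>(2L+1)r$, Lemma 3.3 gives $\|P_{F(c_j)}(\mu_l-\mu_j)\|>r/2$. Hence $|H_{jl}|\le3e^{-u}\le(4k)^{-L-1}$.

Given $f$, choose $j$ to maximize $(4k)^{h(c_j)}|f_j|$. If $h(c_l)>h(c_j)$, then $|f_l|\le|f_j|/(4k)$. Otherwise $|f_l|\le(4k)^L|f_j|$. In both cases $|H_{jl}f_l|\le|f_j|/(4k)$ for $l\ne j$. So
$$|(Hf)_j|\ge\tfrac34|f_j|\ge\tfrac34(4k)^{-L}\|f\|_\infty.$$
The claim follows from $\mathbb E_\pi|\widehat f|^2\ge|(Hf)_j|^2/M$. ∎

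### 3.3 Proof of the Main Theorem and Consequences

*Proof of Theorem 3.1.* We have $\widehat w=\phi_{\mathcal M}/\phi_D$ on the unit ball. By Hoeffding's inequality, $O(\log(1/\delta)/(\rho\eta)^2)$ fresh samples answer one query to accuracy $\eta$, with failure probability $\delta$. So an algorithm of a given cost can be simulated with polynomial overhead and additional failure probability $0.001$. The steps in the proof of Theorem 2.1 fail with total probability at most $0.007$, and symmetrized samples form an anchor source. This proves (b).

For (a), apply Lemma 2.7. In one trial, project $2q$ symmetrized samples onto $H$ and pass them to Lemma 2.8 as $a,y_1,\dots,y_n$, with $\sigma=\sqrt\lambda$. Fix $j$. With probability at least $K^{-4q}$, the anchor is within $K\sqrt{\dim H}$ of $P_H\mu_j$ and all the views come from $D_0(\mu_j)$. Conditioned on this event, the hypotheses of Lemma 2.8 hold. So $K^{O(q)}$ trials give, with probability $0.999$, a list $\mathcal C$ of size $M\le K^{O(q)}$ that contains a point within $O(k^{1/q}\sqrt{\log K})$ of every $\mu_j$.

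Take $s=\lceil k^{2/q}\rceil$. Then $L+2=O(q^2\log K/\log k)$ and $u=O(q^2\log K)$. Some $r=O(k^{1/q}q^2\log K)$ is therefore at least $25u\sqrt s$ and at least four times the list error. Since $q\le\log_2k$,
$$(2L+2)r=O(k^{1/q}q^3\log^2K),$$
which is at most $\gamma$ when $C$ is large. Lemma 3.4 gives $\kappa=K^{-O(q^2)}$, and Lemma 2.9 completes the proof. ∎

**Corollary 3.5.** *Let $D$ have scale $1$ and let $w_{\min}\ge k^{-O(1)}$. The parameters of $\mathcal M$ can be learned to error $\varepsilon$, with probability $0.99$, in time*

1. *$\mathrm{poly}(d/\varepsilon)\,k^{O(1/\beta^2)}$ if $\gamma\ge C_\beta k^\beta$, for $\beta\in(0,1)$;*
2. *$\mathrm{poly}(d/\varepsilon)\,k^{O(\log^4k)}$ if $\gamma\ge C\log k$;*
3. *$\mathrm{poly}(d/\varepsilon)\exp(O(\gamma^{-2}\log^6k))$ for any given $\gamma\in(0,1]$, if $D$ is infinitely divisible.*

*Proof.* For $\|t\|\le1$ we have $\operatorname{Re}\phi_D(t)\ge0.9\cos1-0.1\ge1/3$. So Theorem 3.1 applies with $T=1$ and $\rho=1/3$. Part (b) gives item 2. For item 1, use part (a) with $q=\lceil2/\beta\rceil$. If this exceeds $\log_2k$, then $k$ is bounded in terms of $\beta$, and we use $q=1$ with a larger $C_\beta$.

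For item 3, the Lévy–Khintchine formula and the inequality $1-\cos nx\le n^2(1-\cos x)$ give $|\phi_D(nt)|\ge|\phi_D(t)|^{n^2}$ for positive integers $n$. Apply part (b) with $T=\lceil C\log k/\gamma\rceil$ and $\rho=3^{-T^2}$. ∎

**Corollary 3.6.** *If $D$ is SFD with constant parameters, then $\mathcal M$ can be learned in time $\mathrm{poly}(d,k,1/w_{\min},1/\gamma,1/\varepsilon)$.*

*Proof.* Here $K=\mathrm{poly}(d,k,T,1/w_{\min})$. So some polynomially large $T\ge1$ satisfies $\gamma T\ge Ck\log^2K$. Apply Theorem 3.1(a) with $q=1$. ∎

## 4 Limits

The following elementary examples show the role of our hypotheses.

**The bandwidth is nearly optimal.** The argument is a moment-matching one, in the spirit of [RV17, QGR+22].

**Proposition 4.1.** *Let $N\ge12$ and $d\ge1$ be integers, let $k=N^d$, and suppose $\gamma T\le d/33$. There are $k$ $\gamma$-separated frequencies and two weight vectors, with entries at least $1/(2k)$, that differ by $1/k$ in some entry and whose signals differ by at most $2^{-dN/6}$ on $\{\|t\|\le T\}$.*

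*Proof.* By a volume bound, the ball of radius $N\gamma$ contains $k$ points that are $\gamma$-separated. Let $n=\lceil dN/6\rceil$. The polynomials of degree less than $n$ form a space of dimension $\binom{n-1+d}d\le(eN/4)^d<k$. So some real $f$ with $\|f\|_\infty=1$ annihilates all of them. Taylor's theorem gives $|\widehat f(t)|\le k(eN\gamma T/n)^n\le k2^{-n}$. Use the weights $(1\pm f_j/2)/k$. ∎

Taking $N$ to be a large power of $\log k$ shows that inverse quasi-polynomial accuracy requires $\gamma T=\Omega(\log k/\log\log k)$.

**Positive weights are needed in Theorem 2.1.** Let $v$ be a random unit vector. The signal $((1-e^{\mathrm i\gamma\langle v,t\rangle})/2)^{k-1}$ has $k$ frequencies that are $\gamma$-separated, and it has a coefficient of modulus at least $1/k$. Its modulus is at most $2^{1-k}$ unless $|\langle v,t\rangle|>1/\gamma$. For a fixed query of norm at most $T$, that event has probability at most $2e^{-d/(2\gamma^2T^2)}$. So an oracle of accuracy $2^{1-k}$ can answer $0$ to $e^{\Omega(d/(\gamma T)^2)}$ successive queries.

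**Access to $D$ is needed in Theorem 1.1.** Let $k$ be even, and split $\mathbb R^k$ into two blocks of $k/2$ coordinates. Let $\nu_1$ and $\nu_2$ be uniform on the points $\pm\sqrt{k/2}\,e_l$ in the first and second block, respectively. Each has covariance at most $I$ and $k$ atoms at separation $\sqrt k$. The law $\nu_1*\nu_2$ is a mixture of $k$ translates of $\nu_2$. It is also a mixture of $k$ translates of $\nu_1$, with entirely different locations.

**The mixtures need not be clusterable.** Let $\nu$ be uniform on $\pm\gamma e_1,\dots,\pm\gamma e_{k/2}$. Let $D$ be the law of a sum of $s=\lfloor k/(2\gamma^2)\rfloor$ independent draws from $\nu$, so that $D$ has covariance at most $I$. A sample from $\nu*D$ is a sum of $s+1$ exchangeable draws, one of which is its label. Even given the multiset of draws, the best guess is the most frequent one. By Cauchy–Schwarz, it is correct with probability at most $(1/(s+1)+1/k)^{1/2}$. This tends to zero for $\gamma=o(\sqrt k)$, while Corollary 3.5 still recovers every parameter once $\gamma\ge C\log k$.
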